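\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ls}{\lesssim}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Uniqueness of weak wave maps]{Uniqueness of weak wave maps in two dimensions for arbitrary compact targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite energy weak wave map from $\R^{1+2}$ into any compact
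Riemannian manifold agrees with the strong solution until blow-up, provided
it satisfies the energy inequality. Below the least energy of a harmonic
sphere, no energy inequality is needed. Moreover, every finite energy datum
has exactly one global weak solution with nonincreasing energy. The main step
is a gain of H\"older regularity for weak solutions. It uses no symmetry of
the target, and is obtained by lengthening the time intervals on which each
frequency behaves like a free wave.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $N$ is a smooth closed Riemannian manifold, isometrically embedded
in $\R^m$, and $\pi(y)$ is the orthogonal projection onto $T_yN$. On
$\R\times\R^2$, Greek indices are raised with the metric
$\operatorname{diag}(-1,1,1)$. We write $\p=(\p_t,\nabla)$,
$\Box=\p^\alpha\p_\alpha$ and $u[t]=(u(t),\p_tu(t))$. Wave maps into $N$ are
the solutions of
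\begin{equation}\label{wm}
\Box u=\p_\alpha\big(\pi(u)\big)\,\p^\alpha u .
\end{equation}
The energy $E(t)=\frac12\|\p u(t)\|_{2}^2$ is invariant under the scaling of
this equation.

\subsection{Statement of the results}
There are two notions of solution at the energy level. A \emph{weak solution}
on an interval $I$ is a map $u:I\times\R^2\to N$ with
$\p u\in L^\infty(I;L^2)$ which satisfies \eqref{wm} in the sense of
distributions. The right-hand side is then in $L^\infty L^1$, so $\p u$ has a
representative which is weakly continuous in $L^2$, and we always use it.
\emph{Strong solutions} are locally limits of smooth ones; they are recalled in
Section~\ref{s:strong}. They are unique by construction, but this says nothing
about other weak solutions with the same data.

\begin{theorem}\label{main}
There is $\e_0=\e_0(N)>0$ with the following property. Let $u$ be a weak
solution on $[0,T)$, and let $v$ be the strong solution with $v[0]=u[0]$ and
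maximal time $T_+$. Assume that
\[
E(t)\le E(0)+\e_0\ \text{ for all } t,\qquad\text{or that}\qquad
\p u\in C([0,T);L^2).
\]
Then $u=v$ on $[0,\min(T,T_+))$. In the second case, $T\le T_+$.
\end{theorem}

Let $E_*$ be the least energy of a nonconstant harmonic map $\mathbb S^2\to N$.
If there is none, as for nonpositively curved targets, set $E_*=\infty$.

\begin{theorem}\label{threshold}
Every weak solution with $\sup_tE(t)<E_*$ is the restriction of a global strong
solution. In particular it conserves energy and is determined by its data at
any one time.
\end{theorem}

\begin{theorem}\label{global}
Every finite energy datum has exactly one weak solution on $[0,\infty)$ with
nonincreasing energy. This solution is strong away from finitely many times.
\end{theorem}

\begin{remark}
The constant $E_*$ is optimal for $N=\mathbb S^2$. There, strong solutions can
blow up with energy arbitrarily close to $E_*$ \cite{KST}. Running one of them
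backwards from its blow-up time gives a weak solution whose energy jumps up at
$t=0$, by \eqref{drop} below. It differs from the strong solution with the same
data.
\end{remark}

Masmoudi and Planchon \cite{MP} proved uniqueness in the class
$\p u\in C(\dot H^{d/2-1})$ for $d\ge4$, and proposed the identification of weak
and strong solutions for $d=2$ as a goal. Theorem~\ref{main} answers their
question. Uniqueness holds for $d=1$ \cite{Zh}, and fails in the energy class
for $d=3$, see \cite{Wi}. For $d=2$, global weak solutions were constructed by
M\"uller and Struwe \cite{MS}. Struwe \cite{St99} showed that a weak solution
satisfying the energy inequality agrees with $v$ when $v$ has additional
regularity, including $\p v\in L^1L^\infty$. The case of finite energy data is
recorded as open in \cite{GMS}. Theorem~\ref{global} is the counterpart of the
theorems of Struwe \cite{St85} and Freire \cite{Fr} on the harmonic map heat
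flow.

The proof has two parts. The short one shows that a weak solution in
$L^1C^\gamma$ is strong. It follows the weak solution along the strong flow, as
in Bressan's error formula \cite{Br}, and uses Tataru's stability estimate
\cite{Ta} in dual form. Stability of the strong flow in a weak norm is used in a
similar way by Chen, Holmer and Shen \cite{CHS} for the energy-critical
Schr\"odinger equation. The choice of a time of almost maximal energy, which
gives Theorem~\ref{threshold}, also appears there.

The main part is the proof that $u\in L^8C^\gamma$. For maps independent of time
this is H\'elein's continuity theorem \cite{He}. We use the antisymmetric form of
the equation \cite{He,Ri} and a variant of Tao's gauge \cite{Tao}. Time intervals
depending on the frequency go back to \cite{BC}. Our function spaces are those of
Koch and Tataru \cite{KT}, and deriving their product estimates from bilinear
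restriction theory is an idea of Candy and Herr \cite{CH}. The new ingredient is
the iteration on time partitions in Section~\ref{s:reg}. It is designed to handle
the action of very high frequencies on a given one, for which our estimates give
no decay in the ratio of the frequencies.

\section{Strong solutions: from small data to large data}\label{s:strong}
Set $\gamma=10^{-6}$. We use the following result of Tao \cite{Tao} and Tataru
\cite{Ta}, in the form given in \cite[Theorem 1.1]{ST2}.

\begin{theorem}\label{small}
Let $s<1$ be close enough to $1$. Smooth data of sufficiently small energy,
constant outside a compact set, have global smooth solutions. The solution map
extends continuously to small data in $\dot H^1\times L^2$, and
\begin{equation}\label{lip}
\sup_t\|v[t]-v'[t]\|_{\dot H^s\times\dot H^{s-1}}\ls
\|v[0]-v'[0]\|_{\dot H^s\times\dot H^{s-1}} .
\end{equation}
\end{theorem}

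We fix such an $s\in(1-\gamma,1)$. Data of energy at most $\e_1\ll1$ in a ball
$B$ extend to data of energy $O(\e_1)$ which are constant outside $3B$: reflect
across $\p B$, and cut off outside a circle on which the map has small
oscillation. If the data are smooth, there is also a smooth small datum which
agrees with them on $\frac12B$. By finite speed of propagation,
Theorem~\ref{small} thus defines a solution in the cone with base $B$. A
\emph{strong solution} is a map with $\p v\in C(L^2)$ which agrees with this
solution in every cone whose base has energy at most $\e_1$ \cite{ST1}. After
decreasing $\e_1$, we have the following facts, see \cite[Section 1]{ST1} and
\cite[Section 1.1]{ST2}.
\begin{itemize}
\item Each finite energy datum has a unique maximal strong solution, on an open
interval $(T_-,T_+)$. It is a weak solution and conserves energy.
\item If $T_+<\infty$, there is $x_0$ such that $v(t)$ has energy at least $\e_1$
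in $B(x_0,T_+-t)$ for all $t<T_+$.
\item If $E<E_*$, the solution is global (the threshold theorem).
\end{itemize}
If $T_+<\infty$, the equation shows that $v[t]$ has a weak limit $v[T_+]$. By the
second fact and lower semicontinuity,
\begin{equation}\label{drop}
E(T_+)\le E(0)-\e_1 .
\end{equation}

\section{Proof of Theorems \ref{main}, \ref{threshold} and \ref{global}}
Everything reduces to two statements which are local in time. In both, $u$ is a
weak solution on $[0,T)$ with $\limsup_{t\downarrow0}E(t)\le E(0)+\e_0$, and
$\e_0(N)$ is small. By weak continuity this assumption gives
\begin{equation}\label{close}
\|\p u(t)-\p u(0)\|_2^2\le3\e_0\quad\text{for small }t\ge0 .
\end{equation}

\begin{proposition}\label{reg}
We have $u\in L^8(0,T';C^\gamma(\R^2))$ for some $T'>0$.
\end{proposition}

\begin{proposition}\label{loc}
The map $u$ agrees with the strong solution $v$ with the same data for small
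$t\ge0$.
\end{proposition}

Assume these for now. In Theorem~\ref{main}, suppose that $u=v$ on $[0,t_0)$ with
$t_0<\min(T,T_+)$. Then $u[t_0]=v[t_0]$ and $E(t_0)=E(0)$. Under either
assumption Proposition~\ref{loc} applies at $t_0$, so the equality continues past
$t_0$. If $\p u$ is continuous, \eqref{drop} excludes $T_+<T$.

For Theorem~\ref{threshold}, choose $t_0$ with $E(t_0)\ge\sup E-\e_0$. The strong
solution with data $u[t_0]$ is global, and Theorem~\ref{main} applies from $t_0$
in both time directions.

For Theorem~\ref{global}, restart the strong solution from its weak limit at each
blow-up time. By \eqref{drop} this happens at most $E(0)/\e_1$ times, and the
result is a global weak solution with nonincreasing energy. Any other such
solution agrees with it on each successive interval, by Theorem~\ref{main} and
weak continuity.

\subsection{Uniqueness of H\"older solutions}
We deduce Proposition~\ref{loc} from Proposition~\ref{reg}.

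\begin{lemma}\label{dual}
Let $T\le r$, and let $U:[0,T]\times\R^2\to N$ be smooth, with energy at most
$\e_1$ in $B(x_0,4r)$ at each time. Let $f=\pi(U)\Box U$, and let $V_0$ be the
wave map with data $U[0]$ in the cone with base $B(x_0,2r)$. Then for
$\varphi\in C_c^\infty(B(x_0,r);\R^m)$,
\[
\Big|\int(U(T)-V_0(T))\cdot\varphi\,dx\Big|\ls\|\varphi\|_{\frac2{2-s}}
\int_0^T\|f(t)\|_{L^{\frac2{1+s}}(B(x_0,2r))}\,dt .
\]
\end{lemma}

\begin{proof}
Let $V_\tau$ be the wave map with $V_\tau[\tau]=U[\tau]$ in the cone with base
$\{\tau\}\times B(x_0,2r)$. It is the restriction of a global smooth solution of
small energy, and in the cone it depends smoothly on $\tau$. The derivative
$\psi=\p_\tau V_\tau$ solves the linearized equation along $V_\tau$.
Differentiating $V_\tau[\tau]=U[\tau]$ gives $\psi[\tau]=(0,-f(\tau))$.

Let $\zeta$ solve the same linearized equation with
$\zeta[T]=(0,\pi(V_\tau(T))\varphi)$. For $\tau\le t\le T$ it is supported inside
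the cone. Since $\zeta$ is the derivative of a family of small solutions,
\eqref{lip} and Sobolev embedding give
\[
\|\zeta(\tau)\|_{\frac2{1-s}}\ls\|\zeta(\tau)\|_{\dot H^s}
\ls\|\pi(V_\tau(T))\varphi\|_{\dot H^{s-1}}\ls\|\varphi\|_{\frac2{2-s}} .
\]
The linearized operator is symmetric on tangent fields, so
$\int(\psi\cdot\p_t\zeta-\p_t\psi\cdot\zeta)\,dx$ is constant in time. Hence
$\p_\tau\int V_\tau(T)\cdot\varphi=\int f(\tau)\cdot\zeta(\tau)$. Now integrate in
$\tau$ and use $V_T(T)=U(T)$.
\end{proof}

By Proposition~\ref{reg} and \eqref{close}, there are $0<T\le r$ such that
$u\in L^1(0,T;C^\gamma)$ and $u(t)$ has energy $O(\e_0)$ in every ball of radius
$5r$ for $t\le T$. Let $w=\eta_h*u$ be a mollification in $x$ at scale $h<r$. By
Poincar\'e's inequality, $w$ stays within $O(\sqrt{\e_0})$ of $N$. Let
$U=\Pi(w)$, where $\Pi$ is the nearest point projection. This map is
$W^{2,\infty}$ in $t$ with values in every $C^k$, so Lemma~\ref{dual} extends to
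it by a further mollification in time. We have
\[
f=\pi(U)\Big(\Pi'(w)\,\eta_h*\Box u+\Pi''(w)(\eta_h*\p^\alpha u,\eta_h*\p_\alpha u)\Big).
\]
For $y\in N$, $\Pi'(y)=\pi(y)$, and $\Pi''(y)$ sends pairs of tangent vectors to
normal vectors. Also $\p u$ is tangent and $\Box u$ is normal. For $|x'-x|\le h$,
both $w(x)$ and $U(x)$ are within $O(h^\gamma\|u(t)\|_{C^\gamma})$ of $u(x')$.
Therefore
\[
|f|\ls h^\gamma\|u(t)\|_{C^\gamma}\,\eta_h*|\p u|^2,\qquad
\|f(t)\|_{\frac2{1+s}}\ls h^{\gamma+s-1}\|u(t)\|_{C^\gamma}E(t).
\]
The last quantity tends to $0$ in $L^1(0,T)$ as $h\to0$. On $B(x_0,2r)$, $U[0]$
equals the same regularization of a small extension of $u[0]|_{B(x_0,3r)}$, and
the latter converges in the energy space. So $V_0(T)\to v(T)$ and $U(T)\to u(T)$
on $B(x_0,r)$. As $x_0$ is arbitrary and $T$ may be decreased,
Proposition~\ref{loc} follows.

\section{Proof of Proposition \ref{reg}}\label{s:reg}
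The part of $u$ at frequency $\la$ trivially behaves like a free wave on
intervals of length $1/\la$. We show that $[0,1]$ can be covered by far fewer
than $\la$ intervals on which this is still true. We fix
\[
p=\tfrac{36}{19},\qquad\sigma=\tfrac3{25},\qquad\delta=10^{-4},
\qquad\text{so that } p<2\ \text{ and }\ \tfrac19<\sigma<\tfrac18-10\delta .
\]

\subsection{Function spaces}
For a right continuous $f:I\to L^2(\R^2)$, let $|f|_{V^q(I)}$ be the supremum of
$(\sum_k\|f(t_{k+1})-f(t_k)\|_2^q)^{1/q}$ over increasing sequences in $I$, and
let $\|f\|_{V^q}=\sup\|f\|_2+|f|_{V^q}$. Define
\begin{align*}
\|\phi\|_{X(I)}&=\inf\big\{\|f_+\|_{V^p(I)}+\|f_-\|_{V^p(I)}:\
\phi=e^{it|D|}f_++e^{-it|D|}f_-\text{ a.e.}\big\},\\
\|\phi\|_{X_\mu(I)}&=\|\phi\|_{X(I)}+\sup_{t\in\R}\,(1+\mu\dist(t,I))^{-2}\|\phi(t)\|_2,\\
\|F\|_{Y(I)}^p&=\sum_\pm\Big|\int^te^{\mp i\tau|D|}F(\tau)\,d\tau\Big|_{V^p(I)}^p .
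\end{align*}
Clearly $\|F\|_Y\ls\|F\|_{L^1L^2}$ and
$\|\phi\|_X\ls\|\phi\|_{L^\infty L^2}+\|\p\phi\|_{L^1L^2}$. If $I$ is divided into
intervals $J$, then
\begin{equation}\label{glue}
\|\phi\|_{X(I)}^p\ls\sum_J\|\phi\|_{X(J)}^p,\qquad
\sum_J\|F\|_{Y(J)}^p\le\|F\|_{Y(I)}^p\le\Big(\sum_J\|F\|_{Y(J)}\Big)^p .
\end{equation}
For $F=\Box\phi$ the two primitives are $-e^{\mp it|D|}(\p_t\pm i|D|)\phi$. Hence
the $p$-variation of $\|\p\phi(t)\|_2$ is $O(\|\Box\phi\|_Y)$, and
\begin{equation}\label{energy}
\|\p\phi\|_{X(I)}\ls\inf_{t\in I}\|\p\phi(t)\|_2+\|\Box\phi\|_{Y(I)} .
\end{equation}

Let $P_\La$ be the spatial projection to $|\xi|\le\La$. Let $\|l\|_{M_\La(I)}$ be
the norm of multiplication by $l$ from $P_\La X(I)$ to $X(I)$. We say that $\phi$
has \emph{frequency} $\ls\mu$ if its space-time spectrum lies in
$|(\tau,\xi)|\ls\mu$. For such $\phi$, put
$\phi^*(t)=\int\mu(1+\mu|t-t'|)^{-4}\|\phi(t')\|_\infty\,dt'$, so that
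$\|\phi(t)\|_\infty+\mu^{-1}\|\p\phi(t)\|_\infty\ls\phi^*(t)$. The effect of $\phi$
on higher frequencies during $J$ is measured by
\[
D_\mu(\phi;J)=\mu^{\frac18}\|\phi^*\|_{L^8(J)}+\|\Box\phi\|_{Y(J)}
+1_{\mu|J|>1}\sup_{K\ge1}K^{-\sigma}\|\phi\|_{M_{K\mu}(J)} .
\]
We write $Q(\phi,\psi)=\p^\alpha\phi\,\p_\alpha\psi$, and $\pp(J)=\int_J\pp$ for
any density $\pp$. The following is proved in Appendix~\ref{a:prod}.

\begin{proposition}\label{prod}
Let $\phi$ and $\psi$ have frequencies $\ls\mu$ and $\ls\nu$, with $\mu\le\nu$.
Let $k$ be a Schwartz function on $\R^{1+2}$ and $k_\mu=\mu^3k(\mu\,\cdot)$. Then:
\begin{enumerate}
\item[(a)] $\|lg\|_{X(J)}\ls(\|l\|_{L^\infty(J;L^\infty)}+\|\p l\|_{L^1(J;L^\infty)})\|g\|_{X(J)}$.
\item[(b)] $\|k_\mu*g\|_{X_\mu(J)}+\mu^{-1}\|\Box(k_\mu*g)\|_{Y(J)}\ls\|g\|_{X_\mu(J)}$.
\item[(c)] $|\int_J\int lF|\ls\|l\|_{X(J)}\|F\|_{Y(J)}$, and
\[
\|P_\la(lF)\|_{Y(J)}\ls\min\big(\|l\|_{M_\la(J)},\la\|l\|_{X(J)}\big)\|F\|_{Y(J)}.
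\]
\item[(d)] $\|Q(\phi,\psi)\|_{Y(J)}\ls(\nu/\mu)^\sigma D_\mu(\phi;J)\,\nu\|\psi\|_{X_\nu(J)}$.
\item[(e)] On each bounded interval $I$ there is a probability density $\pp$ such that
\[
D_\mu(\phi;J)\ls\mu\|\phi\|_{X_\mu(I)}\,\pp(J)^{1/8}\quad\text{for all intervals }J\subset I .
\]
\end{enumerate}
\end{proposition}

The quantity $D_\mu(\phi;J)$ increases with $J$. Up to a constant, it is
subadditive when $J$ is divided into boundedly many intervals. Indeed, if
$\mu|J|>1$, the pieces shorter than $1/\mu$ are handled by (a) and
$\sup_J\phi^*\ls\mu^{1/8}\|\phi^*\|_{L^8(J)}$.

\subsection{Reduction and frequency envelopes}
Let $G\in C_c^\infty(\R^m)$ take values in symmetric matrices and equal $2\pi-1$
on $N$. Put $\rho=G(u)$. Since $\rho^2=1$ and $\rho\,\p u=\p u$, equation
\eqref{wm} becomes
\begin{equation}\label{anti}
\Box u=\Omega_\alpha\p^\alpha u,\qquad\Omega_\alpha=\tfrac14[\p_\alpha\rho,\rho].
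\end{equation}

Extend $u$ to negative times by $u(-t)=2u(0)-u(t)$. Then replace it by
$u(\varsigma(t))$, where $\varsigma$ is smooth, equals $t$ near $0$, is constant
near $\pm\infty$, takes very small values, and has $|\varsigma'|\le1$. Now $u$ and
$\rho=G(u)$ are defined on $\R^{1+2}$. From here on $\phi$ denotes either of them.
By \eqref{close} and dominated convergence, $\p\phi$ is within $O(\sqrt{\e_0})$ in
$L^\infty L^2$ of $(\varsigma'b_0,b_1,b_2)$, for some $b_j\in C_c^\infty(\R^2)$.
After rescaling we may therefore assume that \eqref{anti} holds for $0<t<1$, and
that
\begin{equation}\label{H}
\p\phi=b+q,\qquad\|q\|_{L^\infty L^2}+\|b\|_{L^\infty L^4}+\|\p b\|_{L^\infty L^2}\ls\sqrt{\e_0}.
\end{equation}

Frequencies $\la,\mu,\nu,\La$ range over $\{1,2,4,\dots\}$. Let $\phi^\la$ be a
smooth \emph{space-time} frequency cutoff of $\phi$, with symbol equal to $1$ for
$|(\tau,\xi)|\le\la$ and to $0$ beyond $2\la$. Put $\phi_1=\phi^1$ and
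$\phi_\la=\Delta_\la\phi=\phi^\la-\phi^{\la/2}$ for $\la\ge2$. Define
\[
e_\la(t)^2=\int\la(1+\la|t-t'|)^{-\frac32}\big(\|\p u_\la(t')\|_2^2+\|\p\rho_\la(t')\|_2^2\big)\,dt',
\qquad\la\ge2 .
\]
By \eqref{H}, $e_\la\le\e:=C\sqrt{\e_0}$. We set $e_1=\e$. For $\la\ge2$ and each
$k\ge0$, Bernstein's inequality gives
\begin{equation}\label{tail}
\la^{1-k}\|\p^k\phi_\la(t')\|_2+\la^{-k}\|\p^k\phi_\la(t')\|_\infty\ls e_\la(t')
\le(1+\la|t-t'|)^{\frac34}e_\la(t).
\end{equation}
For $\la=1$, $\p\phi_1$ is $O(\e)$ in $L^\infty(L^4\cap L^\infty)$, and the higher
derivatives are $O(\e)$ in $L^\infty L^2$. On subintervals of $[0,1]$, statements
(d) and (e) therefore hold for $\phi_1$ by H\"older's inequality, with the
conventions $\|\phi_1\|_{X_1(I)}=\e$ and $D_1(\phi_1;J)=\e|J|^{1/8}$. Finally set
\[
c_\la=\sup_\mu\min\Big(\frac\la\mu,\frac\mu\la\Big)^\delta e_\mu,\qquad
\theta_\La=\exp\Big(\e^{-1}\sum_{\mu\le\La}e_\mu^2\Big),
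\]
where $\La=\infty$ is allowed. The function $c_\la$ is continuous, and
$\e\la^{-\delta}\le c_\la\le\e$. For $\mu\le\la$ we have
$1\le\theta_\la/\theta_\mu\le(\la/\mu)^\delta$. The sum $\sum e_\mu(t)^2$ need not
be bounded in $t$, and the weights $\theta$ compensate for this.

\begin{lemma}\label{weights}
We have $\theta_\infty\in L^2(0,1)$, and for every $\La\le\infty$
\[
\sum_\la\min(1,\La/\la)^{\delta/2}c_\la^2\theta_\la\ls\e\,\theta_\La .
\]
\end{lemma}

\begin{proof}
For each interval $I$ we have $\sum_{\la\ge1/|I|}\int_Ie_\la^2\ls\e^2|I|$. Indeed,
in \eqref{H} the term $b$ contributes $O(\e^2\la^{-2})$ to $e_\la^2$, the term
$1_{3I}q$ is handled by Plancherel's theorem, and the rest contributes
$O(\e^2(\la|I|)^{-1/2})$ on $I$. Moreover $e_\la$ is comparable to a constant on
intervals of length $1/\la$. Ordering the frequencies and integrating the highest
one first, we get $\int_0^1(\sum e_\la^2)^n\le n!\,(C\e^2)^n$. This proves the first
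claim. For the second, use
$c_\la^2\theta_\la\le\sum_\mu\min(\la/\mu,\mu/\la)^\delta e_\mu^2\theta_\mu$. The
terms $\mu\le\La$ telescope, because
$e_\mu^2\theta_\mu\ls\e(\theta_\mu-\theta_{\mu/2})$ with $\theta_{1/2}=1$. For
$\mu>\La$ we have $e_\mu^2\theta_\mu\le\e^2(\mu/\La)^{2\e}\theta_\La$.
\end{proof}

\subsection{Clocks}
A \emph{clock} is a family $\bn=(\n_\La)_{\La=1,2,4,\dots,\infty}$ of nonnegative
functions on $[0,1]$. We fix a frequency $\la_*$, on which no constant will depend,
and consider only clocks with finite norm
\[
\|\bn\|=\sum_{\La\le\infty}w_\La\int_0^1\theta_\La\n_\La\,dt,\qquad
w_\La=\min(\La,\la_*)^{\delta/2}.
\]
At frequency $\la$, time is measured with the density
\[
\m_\la=\theta_\la^{-1}\sum_{\La\le\infty}\min(1,\La/\la)^\delta\,\n_\La .
\]
Thus $\m_\la\le\m_\mu\le(\la/\mu)^{2\delta}\m_\la$ for $\mu\le\la$, and
\begin{equation}\label{mass}
\m_{\la_*}([0,1])\le\la_*^{-\delta/2}\|\bn\| .
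\end{equation}
An interval $I=[t,t']\subset[0,1]$ is \emph{$\la$-good} if $\la\m_\la(I)\le\e$. Its
\emph{amplitude} is then
\[
a_\la(I)=\max\Big\{c_\la(t),\ c_\la(t'),\ \la\m_\la(I),\
\Big(\la\int_Ic_\la^2\m_\la\Big)^{1/3}\Big\}\le\e .
\]
A $\la$-good interval is $\mu$-good for $\mu\le\la$, and
$a_\mu(I)\le(\la/\mu)^\delta a_\la(I)$. Put
\[
D_\mu(J)=D_\mu(u_\mu;J)+D_\mu(\rho_\mu;J)+\e^{-1}\operatorname{osc}_Je_\mu^2 .
\]

\begin{definition}
A clock is \emph{admissible} if, for every $\la$ and every $\la$-good $I$,
\begin{align}
\la\|u_\la\|_{X(I)}+\la\|\rho_\la\|_{X(I)}&\le C_*\,a_\la(I)&&\text{if }\la\ge2,\tag{C}\label{C}\\
D_\mu(I)&\le\e^{\frac1{10}}(\mu/\la)^{\frac18-\delta}&&\text{for }\mu\le\la .\tag{D}\label{D}
\end{align}
\end{definition}

Here $C_*$ is a large constant depending on $N$, and $\e$ is chosen after it.
Constants in $\ls_*$ may depend on $C_*$, while those in $\ls$ do not. Both
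conditions persist when the clock is increased. By \eqref{D}, $\theta_\la$ varies
by at most a factor $2$ on each $\la$-good interval.

The clock with $\n_\infty=\theta_\infty$ and no other component has finite norm by
Lemma~\ref{weights}. Its $\la$-good intervals have length at most $\e/\la$, so it is
admissible by \eqref{tail}. The rest of the section proves the following.

\begin{proposition}\label{improve}
If $\bn$ is admissible, there is an admissible clock $\bn''$ with
$\|\bn''\|\le\frac12\|\bn\|+C_\e$.
\end{proposition}

This implies Proposition~\ref{reg}. Indeed, by iteration there is an admissible
clock of norm at most $3C_\e$. By \eqref{mass}, $[0,1]$ is a union of
$O_\e(\la_*^{1-\delta/2})$ intervals which are $\la_*$-good. On each of them,
\eqref{D} gives $\la_*\int\|u_{\la_*}\|_\infty^8\,dt\ls1$. Hence
$\|u_{\la_*}\|_{L^8(0,1;L^\infty)}\ls_\e\la_*^{-\delta/16}$ for every $\la_*\ge2$,
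and $\gamma<\delta/16$.

\subsubsection{Construction of partitions}
Given a clock, a frequency $\La$, an interval and a continuous function
$0<h\le\e$, we cut the interval from left to right. The point $t_{i+1}$ is the first
$t>t_i$ with $\La\m_\La([t_i,t])=h(t)$, or the right endpoint if there is none. The
intervals $J_i=[t_i,t_{i+1}]$ are $\La$-good and finite in number. Since
$\La\m_\La([t_i,t])\le h(t)$ on $J_i$,
\begin{equation}\label{stop}
\big(\La\m_\La(J_i)\big)^3\le3\La\int_{J_i}h^2\m_\La .
\end{equation}
Let $\cP_\La$ be this partition of $[0,1]$ for $h=c_\La$. If $I$ is $\la$-good and
$\La\ge\la$, let $\cP_\La(I)$ be this partition of $I$ for
$h=\max(a_\la(I),c_\La)$.

\begin{lemma}\label{part}
{\rm(i)} If $I$ is $\la$-good, $\La=K\la$ and $1\le q\le3$, then
\[
\Big(\sum_{J\in\cP_\La(I)}a_\La(J)^q\Big)^{1/q}\ls K^{\frac1q+\delta}a_\la(I).
\]
{\rm(ii)} Suppose that each $\theta_\mu$ varies by a bounded factor on $\mu$-good
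intervals. If $g_\mu\ge0$ and $g_\mu(I)\le\mu^{-1}a_\mu(I)^3$ for all
$I\in\cP_\mu$, then the clock $(\theta_\mu g_\mu)_{\mu<\infty}$ has norm
$\ls1+\e\|\bn\|$.
\end{lemma}

\begin{proof}
At an interior partition point, $c_\La(t_{i+1})\le\La\m_\La(J_i)$. Let
$a=a_\la(I)$. In (i) there are at most $K+1$ intervals, and \eqref{stop} gives
\[
\sum_Ja_\La(J)^3\ls K^{3\delta}a^3+K\la\int_I(a^2+K^{2\delta}c_\la^2)\m_\la\ls K^{1+3\delta}a^3 .
\]
H\"older's inequality gives the other values of $q$. In (ii), \eqref{stop} gives
$a_\mu(J_i)^3\ls\mu\int_{J_{i-1}\cup J_i}c_\mu^2\m_\mu$, except for the first and
last intervals. For those two we use
$\mu^{-1}a_\mu^3\theta_\mu^2\ls\mu^{-1/2}$. So the norm is bounded by a multiple of
\[
1+\sum_\mu w_\mu\int\theta_\mu^2c_\mu^2\m_\mu\le
1+\sum_\La w_\La\int\n_\La\sum_\mu\min(1,\La/\mu)^{\delta/2}c_\mu^2\theta_\mu ,
\]
and Lemma~\ref{weights} applies.
\end{proof}

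The gain of $\e$ in (ii) drives the iteration. It requires the third power of the
amplitude, which is why we shall need a gauge transform.

\subsubsection{Consequences of \eqref{C} and \eqref{D}}
Suppose that \eqref{C} holds up to a fixed factor, and let $I$ be $\la$-good. By
\eqref{tail}, \eqref{glue} and Lemma~\ref{part}(i),
\begin{equation}\label{all}
\mu\|\phi_\mu\|_{X_\mu(I)}\ls_*a_\la(I)\cdot
\begin{cases}(\la/\mu)^\delta,&\mu\le\la,\\(\mu/\la)^{\frac1p+\delta},&\mu\ge\la .\end{cases}
\end{equation}
Moreover there is a probability density $\pp_I$ on $I$ with
\begin{equation}\label{div}
D_\la(J)\ls_*a_\la(I)\,\pp_I(J)^{1/8},\qquad J\subset I .
\end{equation}
By (e), only the oscillation of $e_\la^2$ needs an argument. In the integral
defining $e_\la^2$, the part $t'\in I$ has $p$-variation $\ls_*a_\la(I)^2$, by (b)
and the remark before \eqref{energy}. The parts to the left and to the right of $I$
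are monotone on $I$ and at most $a_\la(I)^2$. Since $e_\la^2$ is Lipschitz, so is
$t\mapsto|e_\la^2|^p_{V^p([\inf I,t])}$, and its derivative gives the density.

Suppose that \eqref{D} holds as well. By \eqref{all} and (e), it remains true for
$D_\mu(\phi_\mu;I)$ when $\mu\le2^{20}\la$. Let $J$ be $\La$-good. Call $\mu$
\emph{slow} if $\mu|J|\le1$ and \emph{fast} otherwise. For $k\ge1$, with sums over
$\mu\le\La$,
\begin{equation}\label{mult}
\sum_{\rm slow}\|\p\phi_\mu\|_{L^1(J;L^\infty)}+k^{-\sigma}\sum_{\rm fast}\|\phi_\mu\|_{M_{k\La}(J)}
\ls\sum_\mu(\La/\mu)^\sigma D_\mu(\phi_\mu;J)\ls\e^{\frac1{10}} .
\end{equation}
The same holds with sums over $\mu\le2^{20}\La$. Write $M=M_{k\La}(J)$ for any
bounded $k$. By (a), for these $\mu$,
\begin{equation}\label{mult2}
\|\rho^\mu\|_M\ls1,\qquad\|\phi_\mu\|_M\ls\e^{\frac1{10}}\quad(\mu\ge2).
\end{equation}

\subsection{Gauge transform}
Fix $\la\ge2$. Put $\la_0=2^{10}\la$ and $\La_\pm=2^{\pm10}\La$. Let $R^\La=1$ for
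$\La\le\la_0$. For $\La>\la_0$ let
\[
\omega_\La=\tfrac14[\rho_\La,\rho^{\La_-}],\qquad R_\La=-R^{\La_-}\omega_\La,\qquad
R^\La=R^{\La/2}+R_\La .
\]
By induction, $R_\La$ has spectrum in $\La/4\le|(\tau,\xi)|\le4\La$. Define
$\Omega^\La=\frac14[\p\rho^\La,\rho^\La]$ and the transformed connection
$A^\La=\p R^\La+R^\La\Omega^\La$. Put $A_{\la_0}=\Omega^{\la_0}$ and
$A_\La=A^\La-A^{\La/2}$ for $\La>\la_0$. In the latter case,
\begin{equation}\label{A}
\begin{split}
A_\La={}&-\p R^{\La_-}\omega_\La+R_\La\Omega^\La+\tfrac14R^{\La/2}[\p\rho^{\La/2},\rho_\La]
-\tfrac14R^{\La_-}[\rho_\La,\p\rho^{\La_-}]\\
&+\tfrac14(R^{\La/2}-R^{\La_-})[\p\rho_\La,\rho^\La]+\tfrac14R^{\La_-}[\p\rho_\La,\rho^\La-\rho^{\La_-}].
\end{split}
\end{equation}
Every term contains an undifferentiated factor $\rho_\mu$ with $\La_-<\mu\le\La$.

\begin{lemma}\label{gauge}
For $\La>\la_0$ we have $|R^\La|+\La^{-1}|\p R^\La|\ls\theta_\La/\theta_\la$ on
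$\R^{1+2}$. Moreover $A_{\La,\alpha}=\sum_{\nu\le\La}Z_{\La,\nu}\p_\alpha\rho_\nu$,
with tensors $Z_{\La,\nu}$ independent of $\alpha$. If $J$ is $\La$-good for a clock
as in \eqref{mult}, and $r=\inf_J\theta_\La/\theta_\la$, then
\[
\|R_\La\|_{X(J)}+(\nu/\La)^\delta\|Z_{\La,\nu}\|_{X(J)}\ls r\sum_{\La_-<\mu\le\La}\|\rho_\mu\|_{X(J)} .
\]
\end{lemma}

\begin{proof}
Write $R^\La=R^{\La/2}(1-\omega_\La)+(R^{\La/2}-R^{\La_-})\omega_\La$. As
$\omega_\La$ is antisymmetric and $O(e_\La)$, the operator norm of $1-\omega_\La$
is $1+O(e_\La^2)$. So each step multiplies $\max_{\mu\le\La}|R^\mu|$ by at most
$1+C\sum_{\La_-<\mu\le\La}e_\mu^2$. This bounds $R^\La$. The bound on $\p R^\La$
follows by induction from
$|\p R_\La|\ls\e|\p R^{\La_-}|+\e\La|R^{\La_-}|$.

For slow $\mu\le\La$, (a) now gives $\|R^\mu\|_M\ls r$. Each fast step multiplies
the bound by $1+C\|\omega_\mu\|_M$, and the product of these factors is bounded by
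\eqref{mult} and \eqref{mult2}. Here we apply the entries of $R^{\mu_-}$ first, so
that $\omega_\mu$ always acts on frequencies $\ls\La$. Thus $\|R^\mu\|_M\ls r$ for
all $\mu\le\La$.

Differentiating the recursion gives
$\p R^\mu=\sum_{\nu\le\mu}S_{\mu,\nu}\p\rho_\nu$. For fixed $\nu$, the numbers
$\ell_\mu=\max_{\mu'\le\mu}\|S_{\mu',\nu}\|_M$ vanish for $\mu<\nu$ and satisfy
$\ell_\mu\le(1+C\e^{1/10})\ell_{\mu/2}+Cr$. Hence $\ell_\mu\ls r(\mu/\nu)^\delta$.
Insert this in \eqref{A}. Each term has exactly one factor $R^\mu$ or
$S_{\mu,\nu}$. We place the undifferentiated factor $\rho_\mu$ in $X(J)$ and the
other coefficients in $M$.
\end{proof}

For $\La>\la_0$ and $\mu\le\La$, let $F_{\mu,\La}$ be the sum of the terms
$Z_{\La,\nu}Q(\rho_\nu,u_{\nu'})$ with $\nu\le\La$, $\nu'\le\La_+$ and
$\min(\nu,\nu')=\mu$. Thus $A_{\La,\alpha}\p^\alpha u^{\La_+}=\sum_\mu F_{\mu,\La}$.
For $J$ and $r$ as in the lemma, (c), (d) and \eqref{all} give the cubic bound
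\begin{equation}\label{flux}
\|P_{2\la}F_{\mu,\La}\|_{Y(J)}\ls_*\la r\,(\La/\mu)^{\sigma+3\delta}D_\mu(J)\,a_\La(J)
\sum_{\La_-<\nu\le\La}\|\rho_\nu\|_{X(J)} .
\end{equation}

\subsection{Proof of Proposition \ref{improve}}
We divide the clock by $4$, and then add what is needed to recover \eqref{D} and
\eqref{C}.

\subsubsection{Recovering \eqref{D}}
Let $I$ be $\la$-good for $\bn/4$. Either it is good for $\bn$, with amplitude at
most four times larger, or its amplitude is at least $\e/4$ and it is a union of four
intervals which are good for $\bn$. So $\bn/4$ satisfies \eqref{C} up to a fixed
factor, and also the assumption of Lemma~\ref{part}(ii). Using the partitions and
amplitudes of $\bn/4$, set
\[
g_\mu=\sum_{I\in\cP_\mu}\mu^{-1}a_\mu(I)^3\pp_I,\qquad\bn'=\bn/4+(\theta_\mu g_\mu)_\mu .
\]
Then $\|\bn'\|\le(\frac14+C\e)\|\bn\|+C$.

Let $J$ be $\la$-good for $\bn'$ and $\la=K\mu$. Since $\m'_\la\ge K^{-2\delta}g_\mu$,
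we have $a_\mu(I)^3\pp_I(J\cap I)\le\e K^{2\delta-1}$ for $I\in\cP_\mu$. By
\eqref{div},
\[
D_\mu(J\cap I)\ls_*(\e K^{2\delta-1})^{1/8}.
\]
If $J$ contains more than two interior points of the partition $\cP_\mu$, let $J_0$
run from the second of them to the last. By the stopping rule,
$c_\mu\le\mu\m'_\mu(J)\le\e K^{2\delta-1}$ at both ends of $J_0$. Hence
$D_\mu(J_0)\ls_*a_\mu(J_0)\le\e K^{(2\delta-1)/3}$. The rest of $J$ consists of at most
three pieces $J\cap I$. Thus $\bn'$ satisfies \eqref{D} when $\e$ is small.

\subsubsection{The new clock}
From now on partitions and amplitudes refer to $\bn'$. For $\mu\le\La$, let
$\cP_{\mu,\La}$ be the union of the $\cP_\La(I)$ over $I\in\cP_\mu$, and set
\[
f_{\mu,\La}=\La^{-1}(\La/\mu)^{\sigma+3\delta}\sum_{J\in\cP_{\mu,\La}}D_\mu(J)\,a_\La(J)^2\,\frac{1_J}{|J|}.
\]
By \eqref{div}, H\"older's inequality and Lemma~\ref{part}(i) with $q=16/7$,
\[
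f_{\mu,\La}(I)\ls_*(\La/\mu)^{\sigma-\frac18+5\delta}\mu^{-1}a_\mu(I)^3,\qquad I\in\cP_\mu .
\]
Define
\[
\bn''=\bn'+\e^{-1/2}\Big(\theta_\mu\sum_{\La\ge\mu}(\La/\mu)^{2\delta}f_{\mu,\La}\Big)_\mu .
\]
By Lemma~\ref{part}(ii), the added clock has norm $\ls_*\e^{-1/2}+\e^{1/2}\|\bn'\|$.
So $\|\bn''\|\le\frac12\|\bn\|+C_\e$. For every $\la$ we also have
\begin{equation}\label{dom}
\sum_{\La\ge\la}\ \sum_{\mu\le\La}\frac{\theta_\La}{\theta_\la}f_{\mu,\La}\le\e^{1/2}\m''_\la .
\end{equation}
The clock $\bn''$ inherits \eqref{D}. It remains to prove \eqref{C} with a constant
independent of $C_*$. Let $\la\ge2$, let $I$ be $\la$-good for $\bn''$, and let
$a\ge a_\la(I)$ be its amplitude for $\bn''$.

\subsubsection{The estimate on $u$}
We claim that $\|\Box u_\la\|_{Y(I)}\ls a$. Fix a large frequency $\Gamma$. Below,
sums over $\La$ run over $\la_0\le\La\le\Gamma$, with $R_{\la_0}=0$. Let
$\tilde u_\La=u^{\La_+}-u^{\La_-}$ and
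\[
H=\Box u+\sum_\La\p^\alpha\big(R_\La\p_\alpha(u-\tilde u_\La)\big)-\sum_\La A_{\La,\alpha}\p^\alpha(u-u^{\La_+}).
\]
Both sums have spectrum outside $|(\tau,\xi)|\le2\la$, so $\Delta_\la H=\Box u_\la$.
Computing $\p^\alpha(R^\Gamma\p_\alpha u)$ from \eqref{anti}, we find for $0<t<1$
\begin{equation}\label{eq}
H=\sum_\La A_{\La,\alpha}\p^\alpha u^{\La_+}-\sum_\La\p^\alpha(R_\La\p_\alpha\tilde u_\La)
+R^\Gamma(\Omega-\Omega^\Gamma)_\alpha\p^\alpha u .
\end{equation}
Let $\chi(t)$ be a smooth cutoff at scale $1/\la$, supported inside $I$ and equal to
$1$ at the points of $I$ farther than $1/\la$ from $\p I$. Take $\chi=0$ if
$|I|\le2/\la$. We split $H=(1-\chi)H+\chi H$ and use \eqref{eq} only in the second
term. By (c) and translation invariance,
$\|\Delta_\la(\chi F)\|_{Y(I)}\ls\|P_{2\la}F\|_{Y(I)}$.

\begin{itemize}
\item \emph{The term $(1-\chi)H$.} Grouping terms by their highest frequency gives
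$H=\sum_\nu H_\nu$, where $H_\nu$ has spectrum in $|(\tau,\xi)|\approx\nu$ for
$\nu\ge2$. By \eqref{tail} and Lemma~\ref{gauge},
\[
\|H_\nu(t)\|_2\ls\nu e_\nu(t)\max(1,\nu/\la)^\delta .
\]
Also $e_\nu(t)\le\max(\nu/\la,\la/\nu)^\delta(1+\nu\dist(t,\p I))^{3/4}a$. For
$\nu\gg\la$, four integrations by parts against $1-\chi$ times the kernel of
$\Delta_\la$ gain $(\la/\nu)^4$. By the rapid decay of that kernel,
\[
\|\Delta_\la((1-\chi)H)\|_{L^1(I;L^2)}\ls a\sum_{\nu\le\la}(\nu/\la)^{1-\delta}
+a\sum_{\nu>\la}(\nu/\la)^{\frac74+2\delta-4}\ls a .
\]

\item \emph{The last term of \eqref{eq}.} We have
$|R^\Gamma|\ls\theta_\infty\in L^2(0,1)$, and $\Omega^\Gamma\to\Omega$ in
$L^2((0,1)\times\R^2)$. So this term tends to $0$ in $L^1((0,1)\times\R^2)$. By
Bernstein's inequality its contribution vanishes as $\Gamma\to\infty$. All the other
bounds are uniform in $\Gamma$.

\item \emph{The term containing $A_{\la_0}$.} Its entries are sums of products
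$\rho^{\la_0}Q(\rho_\nu,u_{\nu'})$ with $\nu,\nu'\le2^{20}\la$. By (c), (d),
\eqref{D}, \eqref{all} and \eqref{mult2}, it contributes
\[
\ls_*\e^{\frac1{10}}a\sum_{\mu\le\nu\ls\la}(\nu/\mu)^\sigma(\mu/\la)^{\frac18-\delta}(\la/\nu)^\delta
\ls\e^{\frac1{10}}a .
\]

\item \emph{The terms $F_{\mu,\La}$.} Divide $I$ according to $\cP_{\mu,\La}$. By
\eqref{flux} and \eqref{all}, an interval $J\subset I$ of this partition contributes
$\ls_*\la\int_J(\theta_\La/\theta_\la)f_{\mu,\La}$. By \eqref{dom}, the sum over
$J$, $\mu$ and $\La$ is $\ls_*\e^{1/2}\la\m''_\la(I)\le\e^{1/2}a$.

For each $(\mu,\La)$ at most two pieces $J\cap I$ remain. On these we use
\eqref{flux} with \eqref{D}, with $a_\La\le\e$, and with the bound \eqref{all} for
$\|\rho_\nu\|_{X(I)}$. This gives
$\e a(\La/\la)^{\frac1p-1+2\delta}(\La/\mu)^{\sigma-\frac18+4\delta}$, whose sum is
$\ls\e a$.

\item \emph{The divergence terms.} Let $\La=K\la$. For $J\in\cP_\La(I)$,
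Lemma~\ref{gauge} and \eqref{all} give
\[
K^{-\delta}\La\|R_\La\|_{X_\La(J)}+\La\|\tilde u_\La\|_{X_\La(J)}\ls_*a_\La(J).
\]
Write $2\p^\alpha(R_\La\p_\alpha\tilde u_\La)=\Box g+F$, where $g=R_\La\tilde u_\La$ and
\[
F=R_\La\Box\tilde u_\La-(\Box R_\La)\tilde u_\La
=\p^\alpha\big(R_\La\p_\alpha\tilde u_\La-(\p_\alpha R_\La)\tilde u_\La\big).
\]
We have $\chi\Box g=\Box(\chi g)+2\p_t(\chi'g)-\chi''g$. So (b), \eqref{glue},
\eqref{mult2} and Lemma~\ref{part}(i) give
\[
\|\Delta_\la(\chi\Box g)\|_{Y(I)}\ls\la\|g\|_{X(I)}\ls_*\e^{\frac1{10}}K^{\frac1p-1+2\delta}a .
\]
The first form of $F$, with (b) and (c), gives
$\|P_{2\la}F\|_{Y(J)}\ls_*K^{\delta-1}a_\La(J)^2$. This controls those increments in
$\|P_{2\la}F\|_{Y(I)}$ which lie within a single $J$.

For an increment over any other interval $I'$, test the second form of $F$ against
a free wave $w=P_{2\la}w$ with $\|w(t)\|_2=1$, and integrate by parts. A boundary
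term at a time in $J$ is $\ls_*K^{\delta-1}a_\La(J)^2$. The remaining integrands are
$R_\La Q(w,\tilde u_\La)$ and $\tilde u_\La Q(w,R_\La)$. By (c) and (d), their integrals
over $J\cap I'$ are $\ls_*\La^{-1}K^{\sigma+\delta}D_\la(w;J)a_\La(J)^2$. By (e),
$\sum_JD_\la(w;J)^8\ls\la^8$. So the increment is
\[
\ls_*K^{\sigma+\delta-1}\Big(\sum_{|J\cap I'|>0}a_\La(J)^{16/7}\Big)^{7/8}.
\]
In a partition of $I$, each $J$ overlaps at most two such $I'$. Since $p\ge8/7$,
Lemma~\ref{part}(i) yields
$\|P_{2\la}F\|_{Y(I)}\ls_*K^{\sigma-\frac18+3\delta}a^2$. Both bounds are summable in
$K$.
\end{itemize}
Every term which depends on $C_*$ carries a positive power of $\e$. This proves the
claim. By \eqref{energy} and \eqref{tail}, $\|\p u_\la\|_{X_\la(I)}\ls a$. Since
$\la u_\la$ is a sum of convolutions $k_\la*\p u_\la$, (b) gives
\begin{equation}\label{ubound}
\la\|u_\la\|_{X_\la(I)}\ls a .
\end{equation}

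\subsubsection{The estimate on $\rho$}
We now work only with $\bn''$, for which \eqref{ubound} holds at all frequencies.
Let $J$ be $\La$-good and $v=u^{\La/2}+zu_\La$ with $0\le z\le1$. We first show that
\begin{equation}\label{moser}
\|G'(v)\|_{M_{4\La}(J)}+\|G''(v)\|_{M_{4\La}(J)}\ls1 .
\end{equation}
By Fourier inversion it is enough to bound $e^{iy\cdot v}$ by a power of $n=2+|y|$.
By \eqref{D}, the frequencies with $\La/\mu\ge n^C$ contribute at most $1/n$ to the
middle sum in \eqref{mult}. For each of the other $O(\log n)$ frequencies we apply
\eqref{div}, whose prefactor is at most $1$. This divides $J$ into $O(n^{C'})$
intervals $J'$ on which the whole sum is at most $2/n$.

On $J'$, split $v=v_1+v_2$ into its slow and fast parts. By \eqref{mult} and (a),
$e^{iy\cdot v_1}$ is a bounded multiplier. Also
$\|y\cdot v_2\|_{M_{k\La}(J')}\ls k^\sigma$ for all $k\ge1$, and each multiplication by
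$v_2$ raises the frequency by at most $2\La$. So
$\|(y\cdot v_2)^j\|_{M_{4\La}(J')}\le C^j(j!)^\sigma$, and the exponential series is
bounded. Now \eqref{glue} gives \eqref{moser}.

Next, write
\[
\rho-G(u^\la)=\sum_{\La>\la}\int_0^1G'(u^{\La/2}+zu_\La)\,u_\La\,dz .
\]
For $\La=K\la$, apply \eqref{moser} and \eqref{ubound} on each interval of
$\cP_\La(I)$, and \eqref{tail} outside $I$. The corresponding term has $X_\la(I)$
norm $\ls\La^{-1}K^{\frac34+\delta}a$. So the sum has norm $\ls a/\la$.

Finally, $\p^2G(u^\la)=G'(u^\la)\p^2u^\la+G''(u^\la)(\p u^\la,\p u^\la)$. For
$\mu\le\nu\le\la$, \eqref{ubound} with (a), (b) and (e) gives
\[
\|\p^2u_\mu\|_{X_\la(I)}\ls\mu(\la/\mu)^\delta a,\qquad
\|\p u_\mu\otimes\p u_\nu\|_{X_\la(I)}\ls\mu(\la/\mu)^{\sigma+\delta}a .
\]
For factors at frequency $1$ we use the bounds stated after \eqref{tail}. Summing and
using \eqref{moser}, we get $\|\p^2G(u^\la)\|_{X_\la(I)}\ls\la a$. Now apply
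$\Delta_\la$ to both parts of $\rho$. By (b), $\la\|\rho_\la\|_{X(I)}\ls a$.

Together with \eqref{ubound}, this is \eqref{C} with a constant depending only on $N$.
We take $C_*$ larger than this constant and than the one for the initial clock. This
proves Proposition~\ref{improve}, and with it all three theorems. \qed

\appendix
\section{Product estimates}\label{a:prod}
We prove Proposition~\ref{prod}. For $d>0$ and $q\ge1$,
\begin{equation}\label{sob}
|f|^q_{V^q(J)}\ls d\int_J\big(\|f\|_2+d^{-1}\|f'\|_2\big)^q\,dt .
\end{equation}
To see this, use H\"older's inequality for increments shorter than $1/d$, and
Sobolev's inequality for the others.

\emph{Proof of (a).} The time derivative of $e^{\mp it|D|}\,l\,e^{\pm it|D|}$ has norm
$\ls\|\p l(t)\|_\infty$ on $L^2$, by Calder\'on's estimate for the commutator $[|D|,l]$.

\emph{Proof of (b).} Scale to $\mu=1$. The bound on the supremum is clear. For $t\in J$,
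the function $k*(1_{J^c}g)$ and its derivatives are $O((1+\dist(t,\p J))^{-2})$ in
$L^2$, which suffices. This step allows any fixed polynomial growth of $g$. The function
$1_Jg$ lies in $X(\R)$, so by symmetry we may take $g=e^{it|D|}f$ with $f\in V^p(\R)$.
Then $k*g=e^{it|D|}\tilde f$, where $\tilde f$ is the convolution in time of $f$ with
an operator-valued Schwartz kernel. Thus $\tilde f$ and its derivatives are in $V^p$.
Since $\|f(\cdot+h)-f\|_{L^pL^2}\le|h|^{1/p}|f|_{V^p}$, the function $\p_t\tilde f$ and
its derivatives are in $L^pL^2$. The two primitives in the $Y$ norm are
$-(\p_t+2i|D|)\tilde f$ and $-e^{2it|D|}\p_t\tilde f$. The second is in $V^p$ by
\eqref{sob}.

\medskip
For the other statements we split a product according to the sign of its time frequency.
Given signs $\iota,\iota_1,\iota_2$, let $T$ be the bilinear Fourier multiplier whose
symbol is the indicator of $\iota(\iota_1|\xi|+\iota_2|\eta|)>0$, and let
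\[
B(t)(f,g)=e^{-\iota it|D|}\,T\big(e^{\iota_1it|D|}f,\ e^{\iota_2it|D|}g\big).
\]
Then $e^{\iota_1it|D|}f\cdot e^{\iota_2it|D|}g=\sum_\iota e^{\iota it|D|}B(t)(f,g)$. The
next lemma is proved in Appendix~\ref{a:free}.

\begin{lemma}\label{free}
Let $f\in L^2$ have spectrum in $|\xi|\ls1$. Set
\[
\kappa(t;f)=\sup_{|t'-t|\le1}\|B(t')(f,\cdot)\|_{L^2\to L^2},\qquad
W(J;f)=\sup_{K\ge1,\ \|g\|_2\le1}K^{-\sigma}|B(f,P_Kg)|_{V^p(J)} .
\]
Then $\|B(f,g)\|_{V^2(\R)}\ls\|f\|_2\|g\|_2$ and $\|\kappa(\cdot;f)\|_{L^8}\ls\|f\|_2$.
Moreover $\sum_JW(J;f)^8\ls\|f\|_2^8$ for nonoverlapping intervals $J$.
\end{lemma}

If $f$ and $g$ depend on time, the increment of $B(t)(f(t),g(t))$ from $t$ to $t'$ is
\begin{equation}\label{incr}
B(t')(f(t'),g(t')-g(t))+B(t')(f(t')-f(t),g(t))+(B(t')-B(t))(f(t),g(t)).
\end{equation}
For the last term we use a form of the transference argument of \cite{Ca}. Let
$f\in V^p$. As $p<2$, we can write $f=\sum_jz_jf_j$ with $z_j\ge0$ and
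$z=\sum z_j\ls\|f\|_{V^p}$, where $f_j$ is a step function whose values satisfy
$\sum_i\|f_{j,i}\|_2^2\le1$. This is the embedding $V^p\subset U^2$ of
\cite[Lemma 6.4]{KT}. Choose $j$ with probability $z_j/z$, and let
$\mathbf f=z\sum_i\pm f_{j,i}$ with independent random signs. By Jensen's inequality,
\begin{equation}\label{random}
\mathbb E\|\mathbf f\|_2\ls\|f\|_{V^p},\qquad S(f(t))\le\mathbb E\,S(\mathbf f)
\end{equation}
for every $t$ and every continuous seminorm $S$. We may assume that $\mathbf f$ has the
same spectral localization as $f$. Choose $\mathbf g$ independently in the same way.
Along any partition of $J$, the last term of \eqref{incr} then has $\ell^q$ norm at most
$\mathbb E|B(\mathbf f,\mathbf g)|_{V^q(J)}$.

\emph{Proof of (c).} Let $X^2\supset X$ be defined like $X$, with $V^2$ in place of $V^p$.
Since $\frac1p+\frac12>1$, Young's inequality for Stieltjes integrals gives
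$|\int_{J'}\int gF|\ls\|g\|_{X^2(J')}\|F\|_{Y(J')}$ for all $J'\subset J$. This is the
first statement. For the second, by duality and \eqref{glue} it suffices to bound
$\|lw\|_{X^2(J)}$ for free half-waves $w=P_\la w$ of unit $L^2$ norm. The bound
$\|l\|_{M_\la(J)}$ is immediate. The bound $\la\|l\|_{X(J)}$ follows after scaling from
\eqref{incr} with $f$ constant, and the $V^2$ estimate of Lemma~\ref{free}.

\emph{Proof of (d).} If $\mu|J|\le1$, use $\|\p\phi\|_{L^1(J;L^\infty)}\ls D_\mu(\phi;J)$.
Otherwise write
\[
2Q(\phi,\psi)=\Box(\phi\psi)-\phi\Box\psi-\psi\Box\phi .
\]
We have $\|\phi(t)\|_\infty\ls(1+\mu\dist(t,J))^4D_\mu(\phi;J)$. So the first term is
handled by (b) at frequency $\nu$, with polynomial growth of order $6$. The second is
handled by (b) and the multiplier bound in (c). The third is
$\ls\nu\|\psi\|_{X(J)}\|\Box\phi\|_{Y(J)}$ by (c).

\emph{Proof of (e).} Normalize $\mu=1$ and $\|\phi\|_{X_1(I)}=1$. On $I$ write
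$\phi=\sum e^{\pm it|D|}f_\pm$, with $f_\pm$ of spectrum in $|\xi|\ls1$. Let $\bar\kappa$
and $\bar W$ be the sums over all signs of $\mathbb E\kappa(\cdot;\mathbf f_\pm)$ and
$\mathbb EW(\cdot;\mathbf f_\pm)$. By \eqref{random},
$\|\phi(t)\|_\infty\le\bar\kappa(t)$ on $I$. So $(\phi^*)^8$ has bounded integral over
$I$, and it serves as a density for the first term of $D_1$. For the second term, take
the derivative of the Lipschitz function $t\mapsto\|\Box\phi\|^p_{Y([\inf I,t])}$. For
$|J|>1$, \eqref{incr} and \eqref{random} give
\[
K^{-\sigma}\|\phi\|_{M_K(J)}\ls\omega(J):=\|\bar\kappa\|_{L^8(J)}+\sum_\pm|f_\pm|_{V^p(J)}+\bar W(J).
\]
Let $\Phi(t)$ be the supremum of $\sum\omega(J)^8$ over nonoverlapping intervals in
$I\cap(-\infty,t]$. It is nondecreasing, and bounded by Lemma~\ref{free}. For $|J|>1$ we
have $\omega(J)^8\le\int_J(\Phi(t+1)-\Phi(t-1))\,dt$, and this integrand has bounded
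integral over $\R$. Adding the three densities and normalizing proves (e). \qed

\section{Products of free waves}\label{a:free}
We prove Lemma~\ref{free}. We use the Strichartz estimate
$\|e^{it|D|}P_\nu f\|_{L^4L^\infty}\ls\nu^{3/4}\|f\|_2$, and the bilinear restriction
theorem for the cone \cite{Wo,Tao2,LV} in the sharp form of Candy \cite{Ca} (the massless
case of his Klein--Gordon estimate). It reads as follows. Let $f,g$ have spectra in
$|\xi|\approx\nu_1$ and $|\eta|\approx\nu_2$, within sectors of aperture $\ls\vartheta$ at
angular distance $\approx\vartheta$. Let $\underline\nu=\min\nu_j$ and
$\bar\nu=\max\nu_j$. Then for $\frac43<q\le2$,
\begin{equation}\label{bil}
\|e^{it|D|}f\,e^{it|D|}g\|_{L^qL^2}\ls\vartheta^{\frac12-\frac2q}\,\underline\nu^{1-\frac1q}
(\bar\nu/\underline\nu)^{\frac1q-\frac12}\|f\|_2\|g\|_2 .
\end{equation}
We normalize $\|f\|_2=1$. The bound $\|B(t)(f,g)\|_2\ls\|g\|_2$ follows from
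$\|\hat f\|_1\ls1$.

\emph{The bound on $\kappa$.} The symbol of $T$ is $0$, $1$, the indicator of
$|\eta|<|\xi|$, or one minus that indicator. Split the set $|\eta|<|\xi|\ls1$ according to
the smallest dyadic interval containing both radii. The intervals of length $2^{-k}$
contribute an operator of norm at most
$(\sum_j\|e^{\iota_1it|D|}f_{k,j}\|_\infty^2)^{1/2}$, where the $f_{k,j}$ are the
projections of $f$ to disjoint annuli of width $2^{-k-1}$. This function of $t$ is $O(1)$
in $L^4$ and $O(2^{-k/2})$ in $L^\infty$, so it is summable over $k$ in $L^8$. The local
supremum costs nothing, because $T(e^{\iota_1it|D|}f,\cdot)$ has bounded time frequency.

\emph{Decomposition.} Split $f$ and $g$ dyadically, with $\nu_1,\nu_2\in2^{\mathbb Z}$.
Make a Whitney decomposition in the angle $\vartheta$ between $\iota_1\xi$ and
$\iota_2\eta$. If $\iota_1\ne\iota_2$ and $\nu_1\approx\nu_2$, also localize the output to
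$|\xi+\eta|\approx\beta\nu_1$, with dyadic $\vartheta\ls\beta\ls1$. Otherwise put
$\beta=1$. For fixed $(\nu_1,\nu_2,\vartheta,\beta)$, let $B'$ be the corresponding piece
of $B$. It is a sum over pairs of sectors, each sector occurring boundedly often. With
$\tau=\iota_1|\xi|+\iota_2|\eta|$ we have
$|\tau^2-|\xi+\eta|^2|\approx\nu_1\nu_2\vartheta^2$. So $B'$ has time frequency
$\ls d:=\underline\nu\vartheta^2/\beta$. Put
\[
b(t;g)=\|B'(t)(f,g)\|_2+d^{-1}\|\p_tB'(t)(f,g)\|_2 .
\]
The projection to $\iota\tau>0$ is bounded on $L^qL^2$. Conjugating a factor if necessary,
\eqref{bil} and Bernstein's inequality give
\begin{equation}\label{piece}
d^{\frac1q}\|b(\cdot;g)\|_{L^q}\ls\underline\nu\,\vartheta^{\frac12}\beta^{-\frac1q}
(\bar\nu/\underline\nu)^{\frac1q-\frac12}\|g\|_2,\qquad
b(t;g)\ls\underline\nu(\vartheta\beta)^{\frac12}\|g\|_2 .
\end{equation}
Call the piece \emph{high} if $\nu_2\gg1$ and \emph{low} otherwise. For a high piece, $T$
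is the product or zero. Then
$\|B'(t)(f,\cdot)\|\ls(\sum_j\|e^{\iota_1it|D|}f_j\|_\infty^2)^{1/2}$, where the $f_j$ are
the sector pieces of $f$. By the Strichartz estimate,
\begin{equation}\label{four}
d^{\frac14}\Big\|\sup_{\|g\|_2\le1}b(\cdot;g)\Big\|_{L^4}\ls1 .
\end{equation}

\emph{The bound on $W$.} Take nonoverlapping $J_1,\dots,J_n$ and unit vectors $g_i=P_Kg_i$.
Let $\mathbf b=\sum_i1_{J_i}b(\cdot;g_i)$. By \eqref{sob},
\[
\Big(\sum_i|B'(f,g_i)|_{V^p(J_i)}^p\Big)^{1/p}\ls d^{\frac1p}\|\mathbf b\|_{L^p}.
\]
With random signs, $\mathbf b\le\mathbb E\,b(\cdot;\sum\pm g_i)$. So $\mathbf b$ satisfies
the first bound in \eqref{piece}, for $q=3/2$, with $n^{1/2}$ in place of $\|g\|_2$. Note
that
\[
\frac1p=\frac23\cdot\frac23+\frac13\cdot\frac14=\frac{19}{24}\cdot\frac23 .
\]
For high pieces we interpolate with \eqref{four}, and for low pieces with the second bound
in \eqref{piece}. This bounds $d^{1/p}\|\mathbf b\|_{L^p}$ by
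\[
(\nu_1\vartheta^{\frac12})^{\frac23}(\nu_2/\nu_1)^{\frac19}\,n^{\frac13}
\qquad\text{and}\qquad
\underline\nu\,(\bar\nu/\underline\nu)^{\frac{19}{144}}\,\vartheta^{\frac12}\beta^{-\frac{61}{144}}\,n^{\frac{19}{48}}
\]
respectively. The sum over all pieces is $\ls K^{1/9}n^{19/48}$. Hence, in any family of
nonoverlapping intervals, the $n$-th largest of the numbers
$\sup_g|B(f,P_Kg)|_{V^p(J)}$ is $\ls K^{1/9}n^{-19/144}$. As $\frac{19}{144}>\frac18$,
their $\ell^8$ norm is $\ls K^{1/9}$. As $\sigma>\frac19$, we can sum over dyadic $K$.

\emph{The $V^2$ bound.} The low pieces are covered by the last argument with $n=1$. For
fixed $\nu_2\gg1$, \eqref{sob} and \eqref{piece} with $q=2$ give the summable bound
$\nu_1\vartheta^{1/2}$ times the norm of the dyadic piece of $g$. The outputs for different
$\nu_2$ are almost orthogonal, so their $V^2$ seminorms add in $\ell^2$. \qed

\begin{thebibliography}{99}
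\bibitem{BC} H. Bahouri and J.-Y. Chemin, \emph{\'Equations d'ondes quasilin\'eaires et estimations de Strichartz}, Amer. J. Math. 121 (1999).
\bibitem{Br} A. Bressan, \emph{Hyperbolic systems of conservation laws}, Oxford University Press, 2000.
\bibitem{Ca} T. Candy, \emph{Multi-scale bilinear restriction estimates for general phases}, Math. Ann. 375 (2019); arXiv:1707.08944.
\bibitem{CH} T. Candy and S. Herr, \emph{On the division problem for the wave maps equation}, Ann. PDE 4 (2018); arXiv:1807.02066.
\bibitem{CHS} X. Chen, J. Holmer and S. Shen, \emph{Uniqueness of global weak solutions for the defocusing energy-critical NLS}, arXiv:2611.14175.
\bibitem{Fr} A. Freire, \emph{Uniqueness for the harmonic map flow from surfaces to general targets}, Comment. Math. Helv. 70 (1995).
\bibitem{GMS} J. Giesselmann, E. M\"ader-Baumdicker and D. J. Stonner, \emph{A posteriori error estimates for wave maps into spheres}, arXiv:2010.07552.
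\bibitem{He} F. H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, 2nd ed., Cambridge University Press, 2002.
\bibitem{KT} H. Koch and D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005).
\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008).
\bibitem{LV} S. Lee and A. Vargas, \emph{Sharp null form estimates for the wave equation}, Amer. J. Math. 130 (2008).
\bibitem{MP} N. Masmoudi and F. Planchon, \emph{Unconditional well-posedness for wave maps}, arXiv:1111.4374.
\bibitem{MS} S. M\"uller and M. Struwe, \emph{Global existence of wave maps in $1+2$ dimensions with finite energy data}, Topol. Methods Nonlinear Anal. 7 (1996).
\bibitem{Ri} T. Rivi\`ere, \emph{Conservation laws for conformally invariant variational problems}, Invent. Math. 168 (2007).
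\bibitem{ST1} J. Sterbenz and D. Tataru, \emph{Energy dispersed large data wave maps in $2+1$ dimensions}, Comm. Math. Phys. 298 (2010); arXiv:0906.3384.
\bibitem{ST2} J. Sterbenz and D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. 298 (2010); arXiv:0907.3148.
\bibitem{St85} M. Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces}, Comment. Math. Helv. 60 (1985).
\bibitem{St99} M. Struwe, \emph{Uniqueness for critical nonlinear wave equations and wave maps via the energy inequality}, Comm. Pure Appl. Math. 52 (1999).
\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001).
\bibitem{Tao2} T. Tao, \emph{Endpoint bilinear restriction theorems for the cone, and some sharp null form estimates}, Math. Z. 238 (2001).
\bibitem{Ta} D. Tataru, \emph{Rough solutions for the wave maps equation}, Amer. J. Math. 127 (2005).
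\bibitem{Wi} K. Widmayer, \emph{Non-uniqueness of weak solutions to the wave map problem}, arXiv:1310.4419.
\bibitem{Wo} T. Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. 153 (2001).
\bibitem{Zh} Y. Zhou, \emph{Uniqueness of weak solutions of $1+1$ dimensional wave maps}, Math. Z. 232 (1999).
\end{thebibliography}
\end{document}
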